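\documentclass{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\br}{\mathfrak{br}}
\newcommand{\pic}{\mathfrak{pic}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\bBr}{\overline{\mathrm{Br}}}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Cat}{Cat}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\val}{val}
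\DeclareMathOperator{\crit}{crit}

\title{Brauer groups of Lubin--Tate spectra at the prime 2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the Brauer group of $K(n)$-local modules over every Lubin--Tate spectrum of residue characteristic $2$, the case excluded from the theorem of Hopkins and Lurie. After a finite extension of the residue field, each class is represented by a twisted group algebra of a torus, and it is determined up to torsion by the critical value of a power series attached to the twist. For $2$-complete complex $K$-theory the group is $\mb Z_2\oplus\mb Z/8\oplus\mb Z/2$.
\end{abstract}

\section{Introduction}

The Clifford algebra of a quadratic form is a deformation of an exterior algebra, and it is Azumaya in the graded sense exactly when the form is nondegenerate. Over a complete local ring it is determined by its reduction to the residue field, as is any other Azumaya algebra. Now let $E$ be the Lubin--Tate spectrum of a formal group of height $n\geq1$ over a perfect field $\kappa$, so that $\pi_0E$ is a complete local ring with maximal ideal $\m$ and residue field $\kappa$. Among $K(n)$-local $E$-modules the classical picture fails, because the residue field can itself be Azumaya. Baker--Lazarev found that the topological Hochschild cohomology of $KU/2$ over $KU$ is the completion $KU_2$ \cite{BL}, and Angeltveit showed that a generic multiplication on $2$-periodic Morava $K$-theory has center $E$ \cite{Ang}. These algebras define classes in the $K(n)$-local Brauer group $\Br(E)$, a notion that goes back to Baker--Richter--Szymik \cite{BRS}.

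When $\kappa$ has odd characteristic, Hopkins--Lurie proved that $\Br(E)$ is the product of the Brauer--Wall group of $\kappa$ with a complete filtered group whose successive quotients are $\m^k/\m^{k+1}$ for $k\geq2$ \cite{HL}. Their theorem excludes characteristic $2$, where Morava $K$-theory has no homotopy commutative multiplication \cite{Wur,Str}. Mor computed the groups of classes over $KO_2$ and over the $K(1)$-local sphere that are split by $KU_2$ \cite{Mor24}. Passing from these relative groups to the full Brauer groups requires knowledge of $\Br(E)$ \cite[\S1]{Mor23}, and to our knowledge $\Br(E)$ has not been computed in any example of residue characteristic $2$.

We compute it in all of them. Theorem~\ref{thm:main} gives an isomorphism of abelian groups
\[
\Br(E)\cong\Br(\kappa)\oplus H^1(\kappa;\mb Z/2)\oplus\mb Z/q\oplus\pi_0E.
\]
Here $q=1$ if $n\geq2$. If $n=1$, then $q$ is the largest divisor of $8$ modulo which the Galois character of the formal group is trivial. In particular, $KU/2$ has a multiplication whose Brauer class has order exactly $8$, while at greater heights the Brauer group over an algebraically closed field is torsion-free.

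The method comes from Lawson's construction of radicals \cite{Law}. He treats a map from an Eilenberg--Mac Lane object to the Picard or Brauer spectrum as a cocycle, and its colimit as a twisted group algebra with a universal property. We apply the Brauer version to the Eilenberg--Mac Lane space $BT$ of a torus, dropping the requirement that the cocycle be symmetric monoidal. The algebras that result are the Thom spectra of polarized lattices in \cite[\S3]{HL}. The advantage of working with colimits of categories is that they can be formed one factor of the torus at a time, each step producing a new twist of the remaining factors.

We attach to a twist a power series, its potential, and show that a partial colimit replaces the potential by its critical value in the eliminated variables. This is modeled on Kn\"orrer periodicity for matrix factorizations \cite{Kno} and on the reduction of generating functions \cite{Hor}. It supplies enough Morita equivalences to prove that the critical value is an invariant of the Brauer class. A separate argument, which minimizes the dimension of a representative, shows that twisted tori account for every class after a finite extension of $\kappa$. The group structure then follows from estimates on power series. We do not use the synthetic spectra or the obstruction tower of \cite{HL}.

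We end with two applications. The Brauer group of $KO_2$ has order $16$, and for $n\geq2$ every Azumaya algebra in the $2$-primary $K(n)$-local category is split by a Lubin--Tate spectrum.

\subsection*{Further directions}

At height one our answer resembles $K_3$ of the Witt vectors of $\kappa$ with $2$-adic coefficients, with the critical value in the role of a dilogarithm. We do not construct a map between the two groups.

We also stop short of computing the Brauer group of the $K(1)$-local category at $2$. We show that its order divides $128$, but the exact order depends on the action of the Adams operations on $\Br(KO_2)$, which we have not determined.

\subsection*{Conventions and background}

From now on $\kappa$ has characteristic $2$, and $R=\pi_0E$. Fix a class $t\in\widetilde E^0(\mb{CP}^\infty)$ restricting to a unit $u\in\pi_2E$, and use $u$ to identify each $\pi_{2k}E$ with $R$. Let $v_i$ be the coefficient of $t^{2^i}$ in the $2$-series $[2](t)$. Then $v_0=2,v_1,\dots,v_{n-1}$ is a regular system of parameters, $v_n$ is a unit, and $R/(v_1,\dots,v_{n-1})$ is the ring $\mb W$ of Witt vectors of $\kappa$. The logarithm $\ell$ of the formal group has derivative $\ell'(t)=1-v_1t+\cdots\in R[[t]]$.

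The $\m$-adic order extends to a valuation $\val$ on $R[1/2]$. We write $\cO$ for the completion. Its associated graded ring is $\kappa[v_0^{\pm1},v_1,\dots,v_{n-1}]$, with generators in degree one.

Let $\cC$ be the $\infty$-category of $K(n)$-local $E$-modules, and let $\Cat_\cC$ be the $\infty$-category of presentable $\cC$-linear $\infty$-categories. We write $\br$ for the Picard spectrum of $\Cat_\cC$, so that $\tau_{\geq2}\br=\Sigma^2\gl_1E$. Algebras are associative algebras in $\cC$. We use the following standard facts.
\begin{enumerate}
\item The dualizable objects of $\cC$ are those with finitely generated homotopy, and the invertible objects are $E$ and $\Sigma E$ \cite{HS,BR}. The module $K=E/v_0\otimes\dots\otimes E/v_{n-1}$ admits an algebra structure, and $K\otimes-$ is conservative. Hence a tensor product of nonzero objects is nonzero. The \emph{rank} of $X$ is the dimension of $\pi_*(K\otimes X)$ over $\kappa[u^{\pm1}]$; it is multiplicative.

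\item An algebra $A$ is \emph{Azumaya} if it is nonzero and dualizable and $A\otimes A^\op\to\End(A)$ is an equivalence. Equivalently, $\Mod_A$ is invertible in $\Cat_\cC$. The classes of these categories form the subgroup $\Br(E)\subset\pi_0\br$, and the class of $A$ is zero exactly when $A\simeq\End(X)$ for a nonzero dualizable $X$ \cite[\S2]{HL}, \cite[\S5]{GL}.

\item If $A$ is Azumaya and $e,e'\in\pi_0A$ are nonzero idempotents, then $eAe'\neq0$, and $eAe$ is Azumaya with the same class as $A$.\footnote{The evaluation pairing between right and left $A$-modules is an equivalence, so $M\otimes_AN\neq0$ whenever $M$ and $N$ are nonzero. Thus $N\mapsto eN$ is conservative, and monadicity applies.}

\item Linear categories satisfy descent along a faithful finite Galois extension $E\to E'$ with group $\Gamma'$. An invertible category comes from an Azumaya algebra if its base change does, because a generator can be restricted along $E\to E'$. In particular the kernel of $\Br(E)\to\Br(E')$ is $\pi_{-1}\pic(E')^{h\Gamma'}$. This applies to finite Galois extensions of $\kappa$, and likewise to $KO_2\to KU_2$ \cite[\S6]{GL}, \cite[\S3]{Mor24}.
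\end{enumerate}
Finally, $\Gamma$ is the absolute Galois group of $\kappa$, and $\bBr$ is the colimit of the groups $\Br(E')$ over the finite extensions of $\kappa$ in an algebraic closure $\bar\kappa$.

\section{Twisted tori}

Let $T$ be a torus of rank $r$, with lattice $\Lambda=\pi_2BT$. A basis $e_1,\dots,e_r$ of $\Lambda$ identifies $E^0(BT)$ with $R[[t_1,\dots,t_r]]$.

\begin{defn}
A \emph{twist} of $T$ is a homotopy class of pointed maps $Q\colon BT\to B^2\GL_1E$ whose effect on $\pi_2$, the \emph{linear part} $a\colon\Lambda\to R^\times$, takes values in $1+\m$. We regard $Q$ as a functor $BT\to\Cat_\cC$ and write $\int_TQ$ for its colimit.
\end{defn}

This colimit is also the limit, and evaluation at the basepoint is monadic. Therefore $\int_TQ\simeq\Mod_{A_Q}$, where the \emph{twisted group algebra} $A_Q$ is the Thom spectrum of the loop map $T\to B\GL_1E$. As a module, $A_Q$ is the tensor product of the cofibers $E/(a(e_i)-1)$, so it is dualizable of rank $2^r$.

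Twists form a subgroup of $\widetilde\br{}^0(BT)$, which we write additively. The external sum of twists satisfies $A_{Q\oplus Q'}\simeq A_Q\otimes A_{Q'}$. We say that $Q$ has \emph{order $\geq k$} if it is trivial on the $(2k-2)$-skeleton. The Atiyah--Hirzebruch spectral sequence for $\gl_1E$ is concentrated in even degrees, so this filtration is complete and every linear part occurs. A twist has order $\geq2$ exactly when its linear part is trivial. For $k\geq2$ a twist of order $\geq k$ has a \emph{degree $k$ form}, a homogeneous polynomial in $R[t_1,\dots,t_r]$. Every such polynomial occurs, and the form vanishes exactly when the twist has order $\geq k+1$.

\begin{exam}
For $k\geq2$ and $c\in R$, choose a class on $(\mb{CP}^\infty)^{\wedge k}$ restricting to $c$ on the bottom cell. It defines a twist of $(S^1)^k$ with form $ct_1\cdots t_k$ that is trivial on each proper coordinate subtorus. Its pullbacks along maps $T\to(S^1)^k$ whose components are coordinate projections are the \emph{monomial twists} of degree $k$. Any twist of order $\geq k$ is a convergent sum of monomial twists of degrees $\geq k$.
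\end{exam}

An element $\nu\in\Lambda$ gives a translation map $S^2\times BT\to BT$, and so an operation $\nabla_\nu$ of degree $-2$ on any cohomology of $BT$. These operations commute with each other. On $E^0(BT)$ the operation is the invariant derivation $\partial_\nu$, where $\partial_{e_i}=\ell'(t_i)^{-1}\partial/\partial t_i$.

\begin{defn}
The \emph{gradient} of $Q$ is the homomorphism
\[
\Lambda\to\br^{-2}(BT)=E^0(BT)^\times,\qquad\nu\mapsto U_\nu=\nabla_\nu Q.
\]
We abbreviate $U_{e_i}$ to $U_i$. The \emph{Hessian} of $Q$ is the bilinear form $H(\mu,\nu)=(\partial_\mu U_\nu/U_\nu)(0)$, and $Q$ is \emph{nondegenerate} if $\det H\in R^\times$.
\end{defn}

\begin{prop}\label{prop:gradient}
We have $U_\nu(0)=a(\nu)$, and $\partial_\mu U_\nu/U_\nu$ is symmetric in $\mu$ and $\nu$. If $Q$ has order $\geq k\geq2$ and degree $k$ form $f$, then $U_i=1+\partial f/\partial t_i$ modulo terms of degree $\geq k$. A twist is determined by its gradient.
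\end{prop}

\begin{proof}
The first claim is the definition of $a$. Translation pulls a unit $U$ back to $U\cdot(1+\varepsilon\,\partial_\mu U/U)$, where $\varepsilon$ generates $\widetilde E^0(S^2)$. Thus $\partial_\mu U_\nu/U_\nu=\nabla_\mu\nabla_\nu Q$, which is symmetric. The formula for $U_i$ is the naturality of the Atiyah--Hirzebruch spectral sequence, because $\nabla_{e_i}$ is a partial derivative in ordinary cohomology. Since $R$ is torsion-free, it shows inductively that a twist with trivial gradient has order $\geq k$ for all $k$.
\end{proof}

Put $a_i=1+v_i$ for $0\leq i<n$. The next result is the form in which we meet the noncommutativity of Morava $K$-theory. The power operation in its proof is the one used by Strickland \cite{Str}.

\begin{prop}\label{prop:diagonal}
There is a homomorphism $\delta\colon R^\times\to R/2$ such that every twist satisfies $H(\nu,\nu)\equiv\delta(a(\nu))$ mod $2$. Moreover, $\delta(a_i)\equiv v_{i+1}$ mod $(v_0,\dots,v_i)$.
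\end{prop}

\begin{proof}
For $X$ a point or $\mb{CP}^\infty$ we have $E^0(X\times\mb{RP}^2)=E^0(X)[z]/(2z,z^2)$, where $z$ is the restriction of $t$. Write the total square of $x\in E^0(X)$ as $x^2+D(x)z$, with $D(x)\in E^0(X)/2$. The total square is multiplicative, and the transfer of $1$ is $[2](z)/z=2+v_1z$. Hence
\[
D(xy)=x^2D(y)+y^2D(x),\qquad D(x+y)=D(x)+D(y)+v_1xy.
\]
Define $\delta(a)=D(a)/a^2$.

For the first claim we may take $T=S^1$. Then $H$ is the composite of $Q$ with the Pontryagin square of the bottom class, a stable map $S^4\to\mb{CP}^2$ of degree $2$ on the top cell. So $H$ lies in the Toda bracket $\langle a,\eta,2\rangle\subset\pi_2\gl_1E$, which is a coset of $2R$. On the other hand, the unit $1+\delta(a)z$ is the composite of $a\colon\mb S\to\gl_1E$ with the reduced transfer $\Sigma^\infty\mb{RP}^2\to\mb S$. The transfer is $\eta$ on the bottom cell, so $\delta(a)$ is the same bracket.

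The sum formula gives $D(v_0)=v_1$. For $i\geq1$ we work modulo $I=(v_0,\dots,v_i)$, where $D$ is additive. The total square of a Thom class is a Thom class, so that of $t$ is a unit multiple of $t$ times the formal sum of $t$ and $z$. Therefore $D(t)=t+O(t^2)$, and by naturality $D([2](t))\equiv v_{i+1}t^{2^{i+1}}+\cdots$. If $[2](t)=\sum c_jt^j$, we also have
\[
D([2](t))\equiv\sum_jD(c_j)t^{2j}+\sum_jjc_j^2t^{2j-2}D(t).
\]
The second sum has no term of degree $2^{i+1}$, since $c_j\in I$ for $j<2^{i+1}$. Thus $D(v_i)\equiv v_{i+1}$, and the formula for $\delta(1+v_i)$ follows.
\end{proof}

\begin{exam}\label{ex:standard}
A \emph{standard} twist is a twist of $T_0=(S^1)^n$ with linear part $(a_0,\dots,a_{n-1})$. Modulo $\m$, the Hessians of standard twists are exactly the symmetric matrices with diagonal $(0,\dots,0,v_n)$. The one with $1$'s adjacent to the diagonal and $0$'s elsewhere off the diagonal has determinant $1$ or $v_n$. We may therefore fix a nondegenerate standard twist $Q_\circ$.
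\end{exam}

\section{Critical values}

By Proposition~\ref{prop:gradient}, the differential form $\sum_i\log(U_i)\,\ell'(t_i)\,dt_i$ is closed.

\begin{defn}
The \emph{potential} of $Q$ is the series $W_Q\in\cO[[t_1,\dots,t_r]]$ with $W_Q(0)=0$ and $\partial_\nu W_Q=\log U_\nu$.
\end{defn}

The potential is additive and compatible with pullback. If $Q$ has order $\geq k\geq2$, then $W_Q$ begins with the degree $k$ form of $Q$. For $m\geq2$ put $e(m)=\val(m)+\lfloor\log_2(m-1)\rfloor$. Then $e(m)\leq m-1$ always, and $e(m)\leq m-3$ for $m\geq5$.

\begin{prop}\label{prop:bounds}
Let $Q$ be a twist.
\begin{enumerate}
\item The series $W_Q$ converges at each point with coordinates in $\m$. In its Taylor expansion about such a point, the linear coefficients have valuation $\geq1$ and the coefficients of degree $m\geq2$ have valuation $\geq-e(m)$.
\item If $c$ is the coefficient of $t^I$ in $W_Q$ and $i\neq j$, then $I_iI_jc\in R$.
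\end{enumerate}
\end{prop}

\begin{proof}
About any such point, $\ell'(t_i)$ has coefficients in $R$, and $U_i$ is the product of an element of $1+\m$ with a series over $R$ with constant term $1$. The logarithm of the first factor has valuation $\geq1$. In degrees below $m$, the logarithm of the second involves only the denominators $1,\dots,m-1$. Euler's identity for homogeneous polynomials now gives (1). For (2), the series $\partial^2W_Q/\partial t_i\partial t_j=\ell'(t_i)U_i^{-1}\partial U_i/\partial t_j$ has coefficients in $R$.
\end{proof}

\begin{defn}
Let $Q$ be nondegenerate. By Hensel's lemma the equations $U_i=1$ have a unique solution $t_Q$ with coordinates in $\m$, the \emph{critical point}. The \emph{critical value} is $\crit(Q)=W_Q(t_Q)\in\cO$.
\end{defn}

Modulo $\m^2$, the point $t_Q$ is $-H^{-1}$ applied to the vector $(a(e_i)-1)$. Note that signs can be ignored in the associated graded ring of $\cO$.

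\begin{prop}\label{prop:perturb}
Let $Q$ be a nondegenerate standard twist, and let $\epsilon$ have order $\geq k\geq3$ and degree $k$ form $f$. Put $w=f(H^{-1}v)\in\kappa[v_0,\dots,v_{n-1}]$, where $v=(v_0,\dots,v_{n-1})$. Then $\crit(Q+\epsilon)-\crit(Q)$ has valuation $\geq k$, and its class in degree $k$ is
\[
\Phi_k(w)=\begin{cases}w+v_nv_0^{-1}(\partial w/\partial v_{n-1})^2&\text{if }k=3,\\ w&\text{if }k\geq4.\end{cases}
\]
\end{prop}

\begin{proof}
We first claim that each term $ct^I$ of $W_\epsilon-f$ has $\val(c)+|I|\geq k+1$. It suffices to treat the basic monomial twist of $(S^1)^k$, for every $k\geq3$. Its potential is divisible by $t_1\cdots t_k$. Given a term with some $I_l\geq2$, choose two other indices $i$ and $j$. Proposition~\ref{prop:bounds}(2) and the inequality $\val(I_i)\leq I_i-1$ prove the claim.

Let $h=t_{Q+\epsilon}-t_Q$. Proposition~\ref{prop:gradient} shows that $h$ has coordinates in $\m^{k-1}$, and that $h\equiv-H^{-1}(\operatorname{grad}f)(t_Q)$ mod $\m^k$. So the class of $h_i$ in degree $k-1$ is $\partial w/\partial v_i$. By the claim, $W_\epsilon(t_Q+h)$ has valuation $\geq k$ and class $w$.

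Now expand $W_Q(t_Q+h)-W_Q(t_Q)$ in $h$. There is no linear term. The terms of degree $m\geq3$ have valuation at least $m(k-1)-(m-1)\geq k+1$. The quadratic term is $\frac12\sum H'_{ij}h_ih_j$ for a symmetric matrix $H'\equiv H$ mod $\m$. It has valuation $\geq2k-3$, so it matters only for $k=3$. In that case its class is $v_0^{-1}\sum H_{ii}h_i^2$, and Example~\ref{ex:standard} gives the diagonal of $H$.
\end{proof}

\section{Partial colimits}

We now relate potentials to the categories $\int_TQ$. The second part of the next result is essentially known \cite{Ang}, \cite[\S3]{HL}.

\begin{prop}\label{prop:isotropic}
Let $Q$ be a twist of $T$.
\begin{enumerate}
\item Suppose that $T=S\times S'$ with factors of equal rank, and that $Q|_S=0$. If $Q$ is nondegenerate, then $\int_TQ\simeq\cC$, the critical point lies on $S$, and $\crit(Q)=0$.
\item The algebra $A_Q$ is Azumaya if and only if $Q$ is nondegenerate. In that case its class $[Q]\in\Br(E)$ satisfies $[-Q]=-[Q]$.
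\end{enumerate}
\end{prop}

\begin{proof}
Suppose $Q|_S=0$ as in (1), without assuming nondegeneracy. Let $g_l\in E^0(BS)$ be the restrictions of $U_\nu-1$ as $\nu$ runs over a basis for the lattice of $S'$. The Hessian vanishes on the lattice of $S$, so $Q$ is nondegenerate exactly when the $g_l$ reduce to a system of coordinates of $E^0(BS)/\m$.

Taking the colimit over $BS'$ first identifies $\int_TQ$ with the category of modules over an algebra $\mathcal A$ in $\Fun(BS,\cC)$, the twisted group algebra of $S'$ with parameters in $BS$. Its underlying local system is the tensor product of the cofibers of the $g_l$. Consider
\[
F\colon\cC\to\textstyle\int_TQ,\qquad X\mapsto X\otimes\mathcal A.
\]
The right adjoint $N\mapsto N^{hS}$ is conservative, because the Gysin sequence recovers the fiber of $N$ as the iterated cofiber of the coordinates $t_i$ on $N^{hS}$. So $F$ is an equivalence exactly when the unit
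\[
X\to X^{BS}/(g_1,g_2,\dots)
\]
is always an equivalence. This can be tested after tensoring with $K$, and then $\pi_*X^{BS}=(\pi_*X)[[t]]$ is killed by $\m$. If the $g_l$ reduce to coordinates, the unit is therefore an equivalence. Conversely, suppose that it is an equivalence for $X=K$. By Nakayama's lemma, the homotopy of the iterated cofiber is supported on the whole zero locus of $\m$ and the $g_l$. This locus is then a single point, so the $g_l$ form a regular sequence in $\kappa[[t]]$. The quotient is $\kappa$, so they are coordinates. Thus $F$ is an equivalence if and only if $Q$ is nondegenerate.

In that case the equations $g_l=0$ have a solution on $S$. The remaining components of the gradient equal $1$ on $S$, and $W_Q$ vanishes there. This proves (1).

For any $Q$, the dual of the colimit $\int_TQ$ is the limit $\int_T(-Q)$. The coevaluation is the functor $F$ for the twist $Q\oplus(-Q)$ of $T\times T$, with $S$ the diagonal. A dualizable object is invertible exactly when its coevaluation is an equivalence, which proves (2).
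\end{proof}

\begin{prop}\label{prop:fubini}
Let $Q$ be a twist of $T\times Z$, with coordinates $(t,z)$, such that $Q|_T$ is nondegenerate. Let $t(z)$ be the unique solution over $R[[z]]$, with constant terms in $\m$, of the equations $U_\nu(t,z)=1$ for $\nu\in\pi_1T$. Then there is a twist $Q'$ of $Z$ with gradient and potential
\[
U'_\nu(z)=U_\nu(t(z),z),\qquad W_{Q'}(z)=W_Q(t(z),z)-\crit(Q|_T).
\]
It is nondegenerate if and only if $Q$ is, and then
\[
[Q]=[Q|_T]+[Q'],\qquad\crit(Q)=\crit(Q|_T)+\crit(Q').
\]
\end{prop}

We say that $Q'$ is obtained by \emph{eliminating} $T$.

\begin{proof}
The colimits of $Q$ over the fibers of $BT\times BZ\to BZ$ form a local system $\mathcal D$ of invertible categories, that is, an element of $\br^0(BZ)=\pi_0\br\oplus\widetilde\br{}^0(BZ)$. Its first component is $[Q|_T]$, and we define $Q'$ to be its second. Then $\int_{T\times Z}Q\simeq\int_TQ|_T\otimes\int_ZQ'$.

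For a local system of invertible categories on a space $X$, the endomorphism ring of its identity functor is $E^0(X)$. Fiberwise colimits are functorial in functors and natural transformations, and they are linear over $\Fun(BZ,\cC)$. So they induce a map of $R[[z]]$-algebras
\[
\rho\colon R[[t,z]]\to R[[z]].
\]
This is a surjection of complete local rings, and hence a substitution for $t$.

Fiberwise colimit also commutes with translation by $BT\times BZ$, which acts on local systems over $BZ$ through the projection. The gradient of $Q$ is the effect on $\pi_2$ of its orbit map $BT\times BZ\to\Map(BT\times BZ,\Omega^\infty\br)$. Therefore $\rho(U_\nu)=1$ for $\nu\in\pi_1T$, and $\rho(U_\nu)=U'_\nu$ for $\nu\in\pi_1Z$. The first equations say that $\rho(t)=t(z)$, and the second give the gradient of $Q'$.

The chain rule now gives the potential. It also shows that, modulo $\m$, the Hessian of $Q'$ is the Schur complement of the Hessian of $Q|_T$ in that of $Q$. When these are invertible, the critical point of $Q$ is $(t(z_0),z_0)$ for $z_0$ the critical point of $Q'$.
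\end{proof}

\begin{rmk}\label{rmk:schur}
If $Q|_T$ has trivial linear part, then $t(0)=0$. In this case $Q'$ has the same linear part as $Q|_Z$, and its Hessian is exactly the Schur complement.
\end{rmk}

Twists with trivial linear part behave like Clifford algebras.

\begin{prop}\label{prop:clifford}
Let $N$ be a nondegenerate twist with trivial linear part. Then $\crit(N)=0$, and $[N]$ maps to zero in $\bBr$. If $N'-N$ has order $\geq3$, then $[N']=[N]$ in $\Br(E)$.
\end{prop}

\begin{proof}
The critical point is the origin. The Hessian is alternating modulo $2$ by Proposition~\ref{prop:diagonal}, so $r$ is even. The ring $\pi_*A_N$ is free of rank $2^r$, so it is a graded Azumaya algebra by the K\"unneth formula. Its reduction modulo $\m$ is therefore a graded matrix algebra over a graded division algebra. After a finite extension, that division algebra is $\kappa$ in degree zero, so it has dimension $1$ or $2$ over $\kappa[u^{\pm1}]$. The dimension is $1$ because $2^r$ is a square. Lifting a primitive idempotent gives $eA_Ne\simeq E$.

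For the last claim let $X$ be the $4$-skeleton of $BT$. The Thom spectrum $A$ over $\Omega X$ is an algebra mapping to both $A_N$ and $A_{N'}$. The coordinate circles in $\Omega X$ give classes $y_i\in\pi_1A$, and the ordered product of these circles is a section of the $4$-connected map $\Omega X\to T$. So the ordered squarefree monomials in the $y_i$ are bases of $\pi_*A_N$ and $\pi_*A_{N'}$. Any product of two coordinate circles deforms into the section over the subtorus that they span. Hence, already in $\pi_*A$, each $y_i^2$ is a multiple of $u$, and each $y_jy_i$ with $i<j$ is a combination of $u$ and $y_iy_j$. These relations show that $\pi_*A_N\cong\pi_*A_{N'}$ as algebras. Thus $\pi_*(A_{N'}\otimes A_N^\op)$ is a graded matrix algebra over $\pi_*E$, and we again conclude with an idempotent.
\end{proof}

\section{Atomic algebras}

Following \cite{HL}, an algebra $B$ is \emph{atomic} if its unit identifies $\pi_*B$ with $\kappa[u^{\pm1}]$. All modules over an atomic algebra are free, so Morita equivalent atomic algebras are equivalent.

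\begin{defn}
A twist $Q$ of $T_0$ is \emph{atomic} if the elements $a(e_i)-1$ generate $\m$, so that $A_Q$ is atomic. For two atomic twists we write $Q\sim Q'$ if $A_Q\simeq A_{Q'}$ as algebras.
\end{defn}

The first part of the following is due to Hopkins--Lurie \cite[\S3]{HL}.

\begin{prop}\label{prop:atomic}
Let $Q$ and $Q'$ be atomic twists.
\begin{enumerate}
\item Every atomic algebra is the twisted group algebra of a standard twist.
\item If $Q\sim Q'$ and $Q'-Q$ has order $\geq k\geq2$, then its degree $k$ form vanishes modulo $\m$.
\item If for every $k$ there is a twist $Q_k\sim Q'$ with $Q_k-Q$ of order $\geq k$, then $Q\sim Q'$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $B$ be atomic. The group $B\GL_1E$ acts on the space $B\GL_1B$ of $B$-modules equivalent to $B$. Let $Y\to B^2\GL_1E$ be the associated fibration. By the universal property of the colimit, a pointed lift of $-Q$ to $Y$ is a $\cC$-linear functor $\int Q\to\Mod_B$ taking $A_Q$ to $B$, or equivalently an algebra map $A_Q\to B$; compare \cite{AB}. Any such map is an equivalence.

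The long exact sequence shows that $Y$ has no odd homotopy, that $\pi_2Y=1+\m$, and that $\pi_{2k}Y=\m\subset R$ for $k\geq2$. Since $BT_0$ has only even cells, any map from its $2$-skeleton to $Y$ extends. This proves (1).

The fiber $B\GL_1B$ has only odd homotopy, so a pointed lift over any skeleton is unique up to homotopy. In (2), with $B=A_Q$, the lifts of $-Q$ and $-Q'$ can thus be made to agree on the $(2k-2)$-skeleton. Their difference in $H^{2k}(BT_0;\pi_{2k}Y)$ maps to the degree $k$ form, up to sign. In (3), with $B=A_{Q'}$, the map $-Q$ lifts over every skeleton, and uniqueness makes these lifts compatible.
\end{proof}

The converse of (2) comes from computing one colimit in two orders. This construction also keeps track of the critical value.

\begin{prop}\label{prop:move}
Let $Q$ be a nondegenerate atomic twist. There is a nondegenerate atomic twist $Q'\sim Q$ with $\crit(Q')=\crit(Q)$ satisfying whichever one of the following conditions we prescribe.
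\begin{enumerate}
\item Its linear part is a given $a'$, with the elements $a'(e_i)-1$ generating $\m$.
\item The twist $Q'-Q$ has order $\geq k\geq2$, and its degree $k$ form is a given $f$ with coefficients in $\m$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $M(y,w)$ be a sum of monomial twists of $T_0\times T_0$ with form $\sum y_iw_i$, and write $V_i(y,w)$ for the component of its gradient along $w_i$. Then $V_i(y,0)=1+y_i+\cdots$. So the equations $V_i(y,0)=a(e_i)$ have a unique solution $y^0$ with coordinates in $\m$, and these coordinates generate $\m$.

Next we choose a twist $G(y,z)$ of $T_0\times T_0$ that is trivial on both factors. Filter such twists by the skeleta of the second factor. The spectral sequence has coefficients in the reduced $\gl_1E$-cohomology of the first factor, and it is concentrated in even degrees. In case (1), we can therefore take the component of the gradient of $G$ along $z_i$, at $z=0$, to be any $g_i(y)\in1+(y)$. We choose $g_i(y^0)=a'(e_i)/a(e_i)$. In case (2), we can take $G$ to have filtration $k$ in $z$, with
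\[
W_G=\sum_{|I|=k}g_I(y)z^I+O(z^{k+1})
\]
for any $g_I\in(y)\subset R[[y]]$. We choose $\sum g_I(y^0)z^I=f$. Now consider the twist
\[
P(x,y,z)=Q(x)+M(y,z-x)+G(y,z)
\]
of $T_0\times T_0\times T_0$, where $z-x$ is the difference in the torus.

First eliminate $(y,z)$. The restriction $M+G$ of $P$ to $x=0$ is trivial on $y=0$. Its Hessian pairs $y$ with $z$ by the identity matrix in case (2). In case (1) it pairs them by the Jacobian of $y\mapsto(V_i(y,0)g_i(y)-1)_i$, which is invertible because this map carries one basis of $\m/\m^2$ to another. So $M+G$ is nondegenerate, and its class and critical value vanish by Proposition~\ref{prop:isotropic}. For general $x$ the equations in Proposition~\ref{prop:fubini} are still solved on $y=0$, where the $z$-components of the gradient of $P$ are $1$ and its $x$-components are those of $Q$. The result of the elimination is therefore $Q$. Hence $P$ is nondegenerate, $[P]=[Q]$, and $\crit(P)=\crit(Q)$.

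Now eliminate $(x,y)$ instead, and call the result $Q'$. The restriction $Q(x)+M(y,-x)$ of $P$ to $z=0$ is nondegenerate and trivial on $x=0$, with critical point $(0,y^0)$. So $Q'$ is nondegenerate, with the same class and critical value as $P$. In case (1) its linear part is $V_i(y^0,0)g_i(y^0)=a'(e_i)$.

In case (2) its linear part is $a$. If $G$ were zero, the solution $(x(z),y(z))$ would have $x(z)=z$, and the new potential would be $W_Q$. Adding $G$ changes this solution by $O(z^k)$. Since the solution is a critical point, the new potential changes by $W_G(y^0,z)+O(z^{k+1})$. Thus $W_{Q'}-W_Q=f+O(z^{k+1})$.
\end{proof}

\begin{prop}\label{prop:classify}
Let $Q$ and $Q'$ be nondegenerate atomic twists.
\begin{enumerate}
\item If $Q\sim Q'$, then $\crit(Q)=\crit(Q')$.
\item Suppose that $Q'-Q$ has order $\geq k\geq2$ and $Q\not\sim Q'$. Then $Q'\sim Q+\epsilon$, where for some $j\geq k$ the twist $\epsilon$ has order $\geq j$ and its degree $j$ form is nonzero modulo $\m$. In particular, $Q$ and $Q'$ remain inequivalent over every perfect extension of $\kappa$.
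\end{enumerate}
\end{prop}

\begin{proof}
In (1), Proposition~\ref{prop:move}(1) lets us assume that both twists are standard. Applying Propositions~\ref{prop:atomic}(2) and~\ref{prop:move}(2) alternately, we can make $Q'-Q$ have arbitrarily large order without changing $\crit(Q')$. Then Proposition~\ref{prop:perturb} applies.

In (2), use Proposition~\ref{prop:move}(2) to raise the order of $Q'-Q$ for as long as its leading form vanishes modulo $\m$. The process stops by Proposition~\ref{prop:atomic}(3). The last claim follows from Proposition~\ref{prop:atomic}(2).
\end{proof}

\section{Brauer generators}

\begin{defn}
A \emph{framed twist} is a nondegenerate twist $P$ together with a homomorphism $\phi\colon\Lambda\to\mb Z^n$ such that the linear part of $P$ is $\nu\mapsto\prod_ia_i^{\phi(\nu)_i}$.
\end{defn}

Nondegenerate standard twists are framed by the identity. Framed twists are closed under $\oplus$ and under negation, so their classes form a subgroup of $\Br(E)$.

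\begin{prop}\label{prop:generate}
Every element of $\bBr$ is the class of a framed twist over a finite extension of $\kappa$.
\end{prop}

\begin{proof}
Fix a coset of the subgroup of such classes. It contains the class of an Azumaya algebra $B$ with $\m\pi_*B=0$, because we may tensor with $A_{Q_\circ}$. Among all such $B$, over all finite extensions, choose one that minimizes the dimension $d$ of $\pi_*B$ over $\kappa[u^{\pm1}]$. We will show that $d=1$. Then $B$ is atomic, and Propositions~\ref{prop:atomic}(1) and~\ref{prop:isotropic}(2) finish the proof.

Put $s_i=a_ia_{n-1}-1$ for $i<n-1$, and $s_{n-1}=a_{n-1}-1$. These elements generate $\m$. By Proposition~\ref{prop:diagonal}, a twist of $S^1$ with linear part $1+s_i$ is nondegenerate. Let $A_i$ be its algebra, which is $E/s_i$ as a module. The ring $\pi_*(B\otimes A_i)$ contains $\pi_*B$, is killed by $\m$, and has dimension $2d$.

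Let $B'$ be $B$ or one of the $B\otimes A_i$. If $\pi_0B'$ had an idempotent $e\neq0,1$, then $eB'(1-e)$ would be nonzero. One of $eB'e$ and $(1-e)B'(1-e)$ would then have dimension less than $d$, contrary to our choice. The same holds after finite extension, so $\pi_0B'$ is local with residue field $\kappa$. It follows that the homogeneous nonunits of $\pi_*B'$ span a nilpotent ideal $J(B')$, with quotient $\kappa[u^{\pm1}]$ or $\kappa[x^{\pm1}]$ for some $x$ of degree one. Both quotients are commutative, so all commutators in $\pi_*B'$ lie in $J(B')$. Write $J=J(B)$.

Choose extensions $\iota_i\colon E/s_i\to B$ of the unit. For homogeneous $b\in\pi_*B$, the commutator of $\iota_i$ and $b$ vanishes on the bottom cell, so it is given on the top cell by an element $D_i(b)\in\pi_*B$. We have $E/s_i\otimes E/s_i\simeq E/s_i\oplus\Sigma E/s_i$, with generators $1$ and $\xi_i$. Here $\xi_i$ is chosen to map to $1$ when the first factor is projected to its top cell. For any algebra $B''$ with an extension $\iota''\colon E/s_i\to B''$ of its unit, the class $y_i=(\iota_i\otimes\iota'')\xi_i\in\pi_1(B\otimes B'')$ therefore satisfies
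\[
[y_i,b\otimes1]=D_i(b)\otimes1.
\]
There are no signs, because $2=0$ in these rings. Taking $B''=A_i$ shows that $D_i(b)$ is nilpotent. So $D_i(b)\in J$ for all $b$.

Now take $B''=B^\op$. The product of the $\iota_i$ is a map $K'=\bigotimes E/s_i\to B$. Multiplying it by a basis of $\pi_*B$ expresses $B$ as a sum of shifts of $K'$, and the same holds for $B^\op$. The group $\pi_*(K'\otimes K')$ is spanned by external products of the classes $1$ and $\xi_i$. Hence the ring $\pi_*(B\otimes B^\op)$ is generated by $\pi_*B$, by $\pi_*B^\op$, and by the $y_i$. The commutator of $b\otimes1$ with each of these generators lies in $J\otimes1$. So $J\otimes1$ generates a nilpotent ideal, modulo which $\pi_*B\otimes1$ is central.

Finally, $B$ is Azumaya and is a sum of shifts of $K'$, so the action map
\[
\pi_*(B\otimes B^\op)\cong\pi_*\End(B)\to\End_{\kappa[u^{\pm1}]}(\pi_*B)
\]
is surjective. The target is a graded matrix algebra and has no nonzero nilpotent ideal. Left multiplication by each $b$ is thus central in it, and hence scalar. So $d=1$.
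\end{proof}

\section{Brauer invariants}

Besides its critical value, a framed twist has a quadratic invariant. Call a symmetric matrix over $\mb W$ \emph{null} if its entries are divisible by $2$ and its diagonal entries by $4$. Null matrices are preserved by congruence, and they include all symmetric matrices divisible by $4$. So two invertible symmetric matrices differ by a null matrix exactly when their inverses do.

\begin{defn}
Let $\cS(\kappa)$ be the additive group of symmetric matrices $(\sigma_{ij})_{0\leq i,j<n}$ over $\mb W$, modulo null matrices, such that
\[
\sigma_{ii}\equiv v_n\sigma_{i,n-1}^2\pmod2\qquad\text{for all }i.
\]
For a framed twist $P$ with Hessian $H$, let $\sigma(P)$ be the reduction of $\phi H^{-1}\phi^{\mathsf T}$.
\end{defn}

For nondegenerate standard twists, $\sigma(Q)=\sigma(Q')$ exactly when the degree $2$ form of $Q'-Q$ vanishes modulo $\m$.

\begin{exam}\label{ex:ranktwo}
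Fix a twist $C_i$ of $S^1$ with linear part $a_i$, and let $h_i$ be its Hessian. By Proposition~\ref{prop:diagonal}, $h_i\equiv v_{i+1}$ mod $(v_0,\dots,v_i)$. For $c\in R$ let $M_c$ be a monomial twist of $(S^1)^2$ with form $ct_1t_2$.

If $c\not\equiv h_i$ mod $\m$, the twist $P_i(c)=(C_i\oplus-C_i)+M_c$ is framed by $(e_i,-e_i)$. Inverting its Hessian $\left(\begin{smallmatrix}h_i&c\\c&-h_i\end{smallmatrix}\right)$ shows that the only possibly nonzero entry of its invariant is
\[
\sigma_{ii}=2\gamma,\qquad\gamma=c/(c+h_i)^2\in\kappa.
\]
Every nonzero $\gamma$ occurs over $\kappa$ if $i<n-1$, and over a finite extension if $i=n-1$.

If $i<j$ and $c$ is a unit, the twist $P_{ij}(c)=(C_i\oplus C_j)+M_c$ is framed by $(e_i,e_j)$. Its invariant has $\sigma_{ij}=\sigma_{ji}=1/c$, and its other off-diagonal entries vanish.
\end{exam}

\begin{prop}\label{prop:sigma}
The invariants of framed twists are exactly the elements of $\cS(\kappa)$. If $P$ is a framed twist of a torus of rank $r$, then $v_n\sigma(P)_{n-1,n-1}=r$ in $\kappa$.
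\end{prop}

\begin{proof}
By Proposition~\ref{prop:diagonal}, $H(x,x)=v_n\phi(x)_{n-1}^2$ for $x\in\Lambda\otimes\kappa$. Taking $x=H^{-1}\phi^{\mathsf T}e_i$ shows that $\sigma(P)\in\cS(\kappa)$. In characteristic $2$ we also have
\[
r=\operatorname{tr}(HH^{-1})=\sum_lH_{ll}(H^{-1})_{ll}=v_n\sigma(P)_{n-1,n-1}.
\]
Conversely, subtracting the invariants of suitable twists $P_{ij}(c)$, and possibly that of $C_{n-1}$, reduces any element of $\cS(\kappa)$ to a diagonal matrix divisible by $2$. Its entries with $i<n-1$ are realized by the $P_i(c)$. The last entry is realized by a difference of two choices of $C_{n-1}$, whose Hessian can be changed by any element of $2R$.
\end{proof}

We can use elimination to add a framed twist to a standard one. Let $P$ be a framed twist of $T$, and let $Q$ be nondegenerate and standard. Let $N$ be the restriction of $P\oplus Q$ to the subtorus with lattice $\{(\nu,-\phi\nu)\}$, which is complementary to $T_0$. It has trivial linear part, and its Hessian $H_P+\phi^{\mathsf T}H_Q\phi$ is invertible exactly when
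\begin{equation}\label{eq:general}
\det(1+\sigma(P)H_Q)\neq0\quad\text{in }\kappa.
\end{equation}
In that case, eliminating the subtorus gives a nondegenerate standard twist $P*Q$. The inverse of a Schur complement is a block of the inverse matrix. So Proposition~\ref{prop:fubini}, Remark~\ref{rmk:schur} and Proposition~\ref{prop:clifford} give
\begin{equation}\label{eq:star}
\begin{gathered}
\phantom{.}[P]+[Q]=[N]+[P*Q],\\
\sigma(P*Q)=\sigma(P)+\sigma(Q),\qquad\crit(P*Q)=\crit(P)+\crit(Q),
\end{gathered}
\end{equation}
where $[N]$ vanishes in $\bBr$.

\begin{prop}\label{prop:invariants}
Let $\overline\cO$ be the union of the rings $\cO$ for the finite extensions of $\kappa$. There are $\Gamma$-equivariant homomorphisms
\[
\sigma\colon\bBr\to\cS(\bar\kappa),\qquad\lambda\colon\bBr\to\overline\cO
\]
sending the class of a framed twist $P$ to $\sigma(P)$ and $\crit(P)$.
\end{prop}

\begin{proof}
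Both invariants are additive and change sign with $P$. By Proposition~\ref{prop:generate}, we need only show that they vanish when $[P]=0$. In that case the rank $2^r$ of $A_P$ is a square, so $r$ is even.

Consider the affine space of symmetric matrices with diagonal $(0,\dots,0,v_n)$. Condition~\eqref{eq:general} holds at the diagonal matrix, where the determinant is $1+r$. Invertibility is also a nonempty open condition. So after a finite extension there is a $Q$ for which $P*Q$ is defined. After a further extension $P*Q\sim Q$. These two twists have the same $\sigma$ by Proposition~\ref{prop:atomic}(2), and the same critical value by Proposition~\ref{prop:classify}(1). Now apply \eqref{eq:star}.
\end{proof}

\begin{rmk}\label{rmk:natural}
By Proposition~\ref{prop:move}(1), $\lambda[Q]=\crit(Q)$ for every nondegenerate atomic twist. Differences of such classes include all classes of even rank tori, so this property characterizes $\lambda$. Consequently $u^{-1}\lambda$, with values in $\overline\cO\otimes_R\pi_{-2}E$, is independent of our choices and natural in $E$. In particular, the automorphism $[-1]$ of the formal group changes the sign of $\lambda$.
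\end{rmk}

\begin{prop}\label{prop:kernel}
Every $\Gamma$-invariant element $\alpha\in\ker(\sigma)$ has the form $[Q_\circ+\epsilon]-[Q_\circ]$, with $\epsilon$ of order $\geq3$ and defined over $\kappa$. If $\alpha\neq0$, we can arrange that for some $k\geq3$ the twist $\epsilon$ has order $\geq k$ and its degree $k$ form is nonzero modulo $\m$. Every element of $\bBr{}^\Gamma$ is the class of a framed twist over $\kappa$.
\end{prop}

\begin{proof}
Write $\alpha=[P]$ over a finite Galois extension. Since $\sigma(P)=0$, the twist $Q'=P*Q_\circ$ is defined, and the degree $2$ form of $Q'-Q_\circ$ vanishes modulo $\m$. By Proposition~\ref{prop:move}(2), $Q'\sim Q_3+\epsilon_3$ with $Q_3=Q_\circ$ and $\epsilon_3$ of order $\geq3$.

Suppose that $Q'\sim Q_k+\epsilon_k$, with $Q_k$ defined over $\kappa$ and $\epsilon_k$ of order $\geq k$. The Galois conjugates of $Q_k+\epsilon_k$ become equivalent over a finite extension. By Proposition~\ref{prop:atomic}(2), the degree $k$ form of $\epsilon_k$ modulo $\m$ has coefficients in $\kappa$. Let $Q_{k+1}$ be the sum of $Q_k$ and a twist over $\kappa$ of order $\geq k$ with that reduced form. Proposition~\ref{prop:move}(2) continues the induction. The $Q_k$ converge to a twist $Q_\circ+\epsilon$, which is equivalent to $Q'$ by Proposition~\ref{prop:atomic}(3).

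The second claim is Proposition~\ref{prop:classify}(2). The third follows from the first and Proposition~\ref{prop:sigma}.
\end{proof}

Each element of $\ker(\sigma)$ is invariant over some finite extension, so this result describes all of them. By Proposition~\ref{prop:perturb}, $\lambda$ has valuation $\geq3$ on $\ker(\sigma)$.

\section{Torsion classes}

To find the kernel of $\lambda$ we need the critical values of the twists in Example~\ref{ex:ranktwo}. In this section $\equiv$ denotes congruence modulo elements of valuation $\geq3$.

\begin{prop}\label{prop:ranktwo}
With $\gamma=c/(c+h_i)^2$, we have
\[
\crit P_i(c)\equiv\begin{cases}(\gamma+v_1\gamma^2)v_0^2&\text{if }n=1,\\ \gamma v_i^2&\text{if }n\geq2.\end{cases}
\]
For $i<j<n-1$ and $\gamma=1/c$, the element $\crit P_{ij}(c)$ has valuation $\geq2$, and its class in degree $2$ differs by a square from
\[
\gamma v_iv_j+\gamma^2v_0^{-1}(h_iv_j^2+h_jv_i^2).
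\]
\end{prop}

\begin{proof}
Let $t_1,t_2\in\m$. The potential of $M_c$ is divisible by $t_1t_2$. By Proposition~\ref{prop:bounds}(2), its terms have valuation $\geq3$ unless both exponents are at most $2$. We have $\partial W_{M_c}/\partial t_1=(1-v_1t_1+\cdots)\log U_1$ with $U_1=1+ct_2+\cdots$. In $\log U_1$ the coefficient of $t_2^2$ lies in $c^2/2+R$. The coefficient of $t_1t_2^2$ lies in $R$, because $\partial\log U_1/\partial t_1$ is integral. Therefore
\begin{equation}\label{eq:hyperbolic}
W_{M_c}(t_1,t_2)\equiv ct_1t_2+\frac{c^2}2t_1t_2(t_1+t_2)+\frac{v_1c^2}4t_1^2t_2^2.
\end{equation}

At the critical point of $P_i(c)$, both $t_1$ and $t_2$ equal $v_i/(c+h_i)$ modulo $\m^2$, so $t_1\pm t_2\in\m^2$. Proposition~\ref{prop:bounds}(1) shows that $W_{C_i}(t_1)-W_{C_i}(t_2)\equiv0$. The middle term of \eqref{eq:hyperbolic} is also negligible, which leaves $\gamma v_i^2+v_1\gamma^2v_i^4/4$. This is the first formula, since $v_1\in\m$ when $n\geq2$.

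Now let $i<n-1$, so that $v_1$ and $h_i$ lie in $\m$. For $t\in\m$, the elements $\ell(t)-t$ and $\log(a_i)-(v_i+v_i^2/2)$ have valuation $\geq2$. If $U=a_i(1+h_it+\cdots)$ is the gradient of $C_i$, the coefficients of $\ell'(t)\log(U/a_i)$ through degree $3$ lie in $R+\frac12\m^2$. Terms of the potential of degree $\geq5$ are negligible by Proposition~\ref{prop:bounds}(1). Integrating, we find some $b_i\in R$ with
\[
W_{C_i}(t)\equiv\Big(v_i+\frac{v_i^2}2\Big)t+\frac{h_i}2t^2+\frac{b_i}4t^4.
\]
The critical point of $P_{ij}(c)$ is $(\gamma v_j,\gamma v_i)$ modulo $\m^2$. Substitute it into $W_{C_i}(t_1)+W_{C_j}(t_2)+W_{M_c}(t_1,t_2)$. The term $\gamma v_iv_j$ appears three times. The terms $v_i^2t_1/2$ and $v_j^2t_2/2$ cancel the middle term of \eqref{eq:hyperbolic}, whose last term is negligible. The terms containing $b_i$ and $b_j$ are squares in the graded ring, because $\kappa$ is perfect.
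\end{proof}

\begin{prop}\label{prop:high}
If $n\geq2$, then $\lambda$ is injective.
\end{prop}

\begin{proof}
If $\Phi_3(w)=0$, differentiating with respect to $v_{n-1}$ gives $\partial w/\partial v_{n-1}=0$, and so $w=0$. Thus every $\Phi_k$ is injective. By Propositions~\ref{prop:kernel} and~\ref{prop:perturb}, $\lambda$ is injective on $\ker(\sigma)$. So $\ker(\lambda)$ embeds in $\cS(\bar\kappa)$, which is killed by $4$. It remains to show that $\sigma(\alpha)=0$ whenever $\lambda(\alpha)=0$ and $2\sigma(\alpha)=0$.

The diagonal of $\sigma(\alpha)$ is divisible by $2$. By the definition of $\cS$, so is its last row. Modulo $\ker(\sigma)$, then, $\alpha$ is a sum of at most one twist $P_{ij}$ for each $i<j<n-1$ and at most one twist $P_i$ for each $i$. Let $\gamma_{ij}=\gamma_{ji}$ and $\gamma_i$ be their parameters, taken to be zero for absent terms. By Proposition~\ref{prop:ranktwo},
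\[
\sum_{i<j}\gamma_{ij}v_iv_j+v_0^{-1}\sum_{i\neq j}\gamma_{ij}^2h_iv_j^2
\]
is a square in $\bar\kappa[v_0^{\pm1},v_1,\dots,v_{n-1}]$. Its coefficient of $v_0^{-1}$ must vanish:
\[
\sum_{i<n-1}\bar h_i\Big(\sum_{j\geq1}\gamma_{ij}v_j\Big)^2=0.
\]
Here $\bar h_i$ is the linear form of $h_i$ with $v_0$ set to zero. It equals $v_{i+1}$ plus a combination of earlier variables, so $\bar h_0,\dots,\bar h_{n-2}$ are linear coordinates. Differentiating in these coordinates shows that each inner sum is zero, and hence all $\gamma_{ij}$ vanish. Then $\sum\gamma_iv_i^2=0$, so all $\gamma_i$ vanish as well.
\end{proof}

\begin{prop}\label{prop:one}
If $n=1$, then $\ker(\lambda)$ is cyclic of order $8$. It is generated by any of its elements that comes from a torus of odd rank, and its element of order $2$ lies in $\ker(\sigma)$.
\end{prop}

\begin{proof}
Let $F^3=\ker(\sigma)$, and let $F^2$ be the index two subgroup on which $\sigma$ is divisible by $2$. We allow finite extensions of $\kappa$ throughout.

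An element $[Q_\circ+\epsilon]-[Q_\circ]$ of $F^3$ has a cubic form $w=bv_0^3$ as in Proposition~\ref{prop:perturb}. By Proposition~\ref{prop:atomic}(2), $b\in\bar\kappa$ depends only on the class. We have $\Phi_3(w)=(b+v_1b^2)v_0^3$. Given $m\in\mb W$ and either root $b$ of $b+v_1b^2=m$ mod $2$, there is exactly one class in $F^3$ with invariant $b$ and $\lambda=8m$. It exists by successive approximation, using $\Phi_k$ for $k\geq4$. It is unique because, by Proposition~\ref{prop:classify}(2), distinct classes with the same $b$ differ by a nonzero form of some degree $\geq4$. So $\lambda$ maps $F^3$ onto the elements of valuation $\geq3$, with kernel of order $2$.

By Proposition~\ref{prop:ranktwo}, the map induced on $F^2/F^3\cong\bar\kappa$ is $\gamma\mapsto(\gamma+v_1\gamma^2)v_0^2$. It is surjective with kernel $\{0,v_1^{-1}\}$. So $\lambda$ maps $F^2$ onto the elements of valuation $\geq2$, with kernel of order $4$. If $\alpha\notin F^2$, then $2\alpha$ has $\gamma=v_1^{-1}$. Therefore $\lambda(2\alpha)\equiv0$, and $\lambda(\alpha)$ has valuation $\geq2$. We conclude that $\ker(\lambda)$ has order $8$, and that the double of any of its elements outside $F^2$ lies outside $F^3$.

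It now suffices to find an element of order $4$ in $\ker(\lambda)\cap F^2$. Extension of the residue field is injective on $\bBr$, by Propositions~\ref{prop:kernel} and~\ref{prop:classify}(2), so it is bijective on these kernels. We may therefore work over an algebraic closure $L$ of $\bar\kappa(y)$. Choose $\beta\in F^2$ with $\lambda(\beta)=4[y]$, where $[y]$ is the Teichm\"uller lift. The class $2\beta\in F^3$ has an invariant $b$ with $b+v_1b^2=y$. Some automorphism $g$ of $L$ over $\bar\kappa(y)$ moves $b$. Then $g\beta-\beta$ lies in $\ker(\lambda)\cap F^2$, and its double is nonzero.
\end{proof}

\begin{exam}\label{ex:KU}
Let $E=KU_2$ and $t=\mathcal L-1$, for $\mathcal L$ the tautological line bundle. The Picard space of graded complex lines is $\mb Z\times\mb{CP}^\infty$. It has an $E_\infty$-map to $\GL_1KU$ that sends a line in degree $j$ to $(-1)^j$ times its class.\footnote{Apply the map $\pic\to\gl_1K$ from the last section of \cite{Law} to the simplicial ring of continuous functions $\Delta^\bullet\to\mb C$, and realize.} Its homotopy is even, so some twist of $S^1$ with linear part $-1$ factors through it. That twist has gradient $-\mathcal L^m$ for an integer $m$, which is odd by Proposition~\ref{prop:diagonal}. Applying Adams operations gives twists $\langle m\rangle=\psi^m\langle1\rangle$ with gradient $-\mathcal L^m$ for all $m\in\mb Z_2^\times$.

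The potential of $\langle m\rangle$ is $mx^2/2$, where $x=\log(1+t)$. It vanishes at the critical point $t=-2$. So $\alpha=[\langle1\rangle]$ generates $\ker(\lambda)$, and it is the class of a multiplication on $KU/2$.

For an odd integer $m>0$, the twist $\langle1\rangle^{\oplus m}$ has potential $\frac12\sum x_i^2$. On the subtorus where the coordinates sum to zero, it has trivial linear part and a Hessian of determinant $m$. Eliminating this subtorus leaves linear part $-1$ and potential $x^2/2m$, which is the twist $\langle1/m\rangle$. Thus $\psi^{1/m}\alpha=m\alpha$ in $\bBr$. Squares act trivially on $\mb Z/8$, so $\psi^m\alpha=m\alpha$ for all $m\in\mb Z_2^\times$.

A general formal group of height one becomes multiplicative over $\bar\kappa$. There $\Gamma$ acts through its action on coefficients, twisted by $\psi^\chi$ for the character $\chi\colon\Gamma\to\mb Z_2^\times$ of the formal group. Hence $\Gamma$ acts on $\ker(\lambda)\cong\mb Z/8$ through $\chi$.
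\end{exam}

\section{Galois descent}

We can now return from $\bBr$ to $\Br(E)$. Put $q=1$ if $n\geq2$. If $n=1$, let $q$ be the largest divisor of $8$ such that $\chi$ is trivial modulo $q$. We have shown that $\ker(\lambda)^\Gamma\cong\mb Z/q$.

\begin{thm}\label{thm:main}
Let $E$ be a Lubin--Tate spectrum of height $n\geq1$ over a perfect field $\kappa$ of characteristic $2$. There is an isomorphism of abelian groups
\[
\Br(E)\cong\Br(\kappa)\oplus H^1(\kappa;\mb Z/2)\oplus\mb Z/q\oplus\pi_0E.
\]
The first two summands form the subgroup of classes split by a finite extension of $\kappa$. The first three form the torsion subgroup, which is the kernel of $\lambda$.
\end{thm}

\begin{proof}
Let $\kappa'/\kappa$ be finite Galois with group $\Gamma'$, and consider the homotopy fixed point spectral sequence for $\pic(E')$. The modules $\pi_0E'$ and $1+\m\pi_0E'$ have complete filtrations by $\kappa'$-vector spaces, so they have no higher cohomology. In degree $-1$ this leaves $H^1(\Gamma';\mb Z/2)$ and $H^2(\Gamma';\kappa'^\times)$. The group $\kappa'^\times$ is uniquely $2$-divisible, so there are no differentials or extensions between these rows. Together with Proposition~\ref{prop:kernel}, this gives an exact sequence
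\[
0\to\Br(\kappa)\oplus H^1(\kappa;\mb Z/2)\to\Br(E)\to\bBr{}^\Gamma\to0.
\]

We first split off $\Br(\kappa)$, whose elements have odd order. A nonzero class in it is represented by a crossed product of $E'$ with $\Gamma'$, whose homotopy is the classical crossed product. Cutting down by an idempotent gives an even, free representative $\Delta$ such that $\pi_0\Delta/\m$ is a division algebra of odd dimension $d^2>1$. If this were the class of a twist $P$, then $\Delta\otimes A_{-P}\simeq\End(X)$ for some $X$, and the square of the rank of $X$ would be $2^rd^2$. But $\pi_*(K\otimes X)$ is a module over the division algebra, so $d^2$ divides the rank of $X$. This is impossible. It follows that the subgroup $\mathcal B$ generated by $H^1(\kappa;\mb Z/2)$ and the framed twists meets $\Br(\kappa)$ trivially. It surjects onto $\bBr{}^\Gamma$, so $\Br(E)=\Br(\kappa)\oplus\mathcal B$.

The kernel of $\lambda$ on $\mathcal B$ is an extension of $\mb Z/q$ by $H^1(\kappa;\mb Z/2)$. To split it when $n=1$, it is enough to lift the element of order $2$ in $\mb Z/q$ to an element of order $2$. Choose a lift $\beta=[Q_\circ+\epsilon]-[Q_\circ]$ as in Proposition~\ref{prop:kernel}, and put
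\[
P_\epsilon=(Q_\circ+\epsilon)^{\oplus2}\oplus(-Q_\circ)^{\oplus2}.
\]
Equation~\eqref{eq:star} reads $2\beta+[Q_\circ]=[N_\epsilon]+[P_\epsilon*Q_\circ]$. The twists $P_\epsilon*Q_\circ$ and $Q_\circ$ become equivalent over a finite extension, so they are equivalent by Proposition~\ref{prop:classify}(2). Thus $2\beta=[N_\epsilon]$. The same argument with $\epsilon=0$ gives $[N_0]=0$. Since $N_\epsilon-N_0$ has order $\geq3$, Proposition~\ref{prop:clifford} shows that $2\beta=0$.

A torsion subgroup of bounded exponent is a direct summand. So it only remains to identify the torsion-free group $\cM=\lambda(\bBr{}^\Gamma)\subset\cO$. Let $\cM'$ consist of the elements of $\lambda(\ker(\sigma)^\Gamma)$ of valuation $\geq4$, and note that $8\cM\subset\cM'$. The leading forms of elements of $\cM'$ are polynomials in $v_0,\dots,v_{n-1}$. This is automatic for $n=1$, and for $n\geq2$ it follows from Proposition~\ref{prop:kernel} and the injectivity of $\Phi_3$. Proposition~\ref{prop:perturb} shows that every homogeneous polynomial of degree $\geq4$ occurs. It also shows that $\cM'$ is closed: an element of the closure is reached by changing $Q_\circ$ successively in orders $4,5,\dots$ and passing to the limit.

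Thus $\cM'$ and $\m^4$ are complete filtered groups with the same associated graded, which is a free graded $\mb F_2[v_0]$-module. Lifting a homogeneous basis identifies both with the same completion of a free abelian group, so $\cM'\cong\m^4$. Now $\cM$ and $R$ each contain a copy of this group with quotient killed by $16$. They are therefore torsion-free and $2$-adically complete, and their reductions modulo $2$ have the same dimension.\footnote{If the dimension is finite, compare ranks over $\mb Z_2$. If it is infinite, compare the cardinalities of the reductions modulo powers of $2$.} That dimension classifies such groups, so $\cM\cong R$.
\end{proof}

\begin{rmk}
For $n\geq2$ the proof also gives a counterpart of the Hopkins--Lurie filtration. The group $\bBr{}^\Gamma$ is an extension of $\cS(\kappa)$ by a subgroup on which $\val\circ\lambda$ defines a complete filtration, with quotients $\m^k/\m^{k+1}$ for $k\geq3$. The parity of the rank of the torus is a surjection $\Br(E)\to\mb Z/2$. At no height is it split, because every element of $\cS(\kappa)$ of odd parity has order $4$.
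\end{rmk}

\begin{exam}
We have $\Br(KU_2)\cong\mb Z_2\oplus\mb Z/8\oplus\mb Z/2$, and the algebra $KU/2$ of Example~\ref{ex:KU} has order $8$. If $\kappa$ is finite and $n\geq2$, then $\Br(E)\cong\mb Z/2\oplus\prod_{\mb N}\mb Z_2$.
\end{exam}

\section{Remarks on real $K$-theory and the sphere}

Brauer groups of $K(n)$-local spectra and of $K(1)$-local $KO_2$-modules are defined in the same way as $\Br(E)$. Classes that come from them are fixed by $[-1]$, so by Remark~\ref{rmk:natural} they lie in the kernel of $\lambda$. On $KU_2$ the automorphism $[-1]$ takes $\langle1\rangle$ to $\langle-1\rangle=-\langle1\rangle$, and so its fixed subgroup in $\Br(KU_2)$ has order $4$.

\begin{prop}
For $n\geq2$, every Azumaya algebra in $K(n)$-local spectra at the prime $2$ is split by the Lubin--Tate spectrum of the Honda formal group over $\mb F_4$. For $n=1$, the Brauer group of $K(1)$-local spectra at $2$ is finite, of order dividing $128$.
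\end{prop}

\begin{proof}
The Honda group is defined over $\mb F_2$. For $n\geq2$ the kernel of $\lambda$ is then $H^1(\mb F_2;\mb Z/2)$, which dies over $\mb F_4$. For $n=1$, the classes split by $KU_2$ form a group of order $32$ \cite{Mor24}, and the quotient embeds in the fixed subgroup above.
\end{proof}

\begin{prop}
There is an exact sequence
\[
0\to\mb Z/4\to\Br(KO_2)\to\mb Z/2\oplus\mb Z/2\to0.
\]
In particular, the class of the fourth tensor power of the algebra $KU/2$ in Example~\ref{ex:KU} descends to $KO_2$.
\end{prop}

\begin{proof}
The kernel of $\Br(KO_2)\to\Br(KU_2)^{C_2}$ is $\pi_{-1}\pic(KU_2)^{hC_2}$, which is $\mb Z/4$ by \cite[\S5.2]{Mor24}. The obstruction to descending an invariant class lies in $\pi_{-2}\pic(KU_2)^{hC_2}$. We show that this group vanishes, using the spectral sequence with $E_2^{s,t}=H^s(C_2;\pi_t\pic(KU_2))$.

For $t\geq5$ the differential $d_3$ agrees with the one in the additive spectral sequence for $KO_2$ \cite[\S5.2]{MS}. Hence $E_4^{s,t}=0$ for $t\geq7$ and $s\geq3$, and $d_3$ vanishes in bidegree $(6,5)$. The remaining groups near the column we want are in the following bidegrees $(s,t)$:
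\[
\begin{array}{ll}
t-s=0:&(0,0),\ (1,1),\ (3,3);\\
t-s=-1:&(1,0),\ (2,1),\ (6,5);\\
t-s=-2:&(2,0),\ (3,1),\ (5,3).
\end{array}
\]
Each has order $2$, except for $(2,1)$, which has order $4$. The first row survives because $\Sigma KO_2$ has order $8$. The second row therefore receives no differentials. It has total order $16$ and its abutment has order $4$, so it must kill both $(3,1)$ and $(5,3)$.

Finally, let $x$ generate $H^1(C_2;\mb Z/2)$. After the projection $\mb Z_2^\times\to(\mb Z/4)^\times$, the differential $d_2$ on the row $t=0$ is a twisted stable operation $\mathrm{Sq}^2+\epsilon_1x\,\mathrm{Sq}^1+\epsilon_2x^2$. The leading term is present because the symmetry on $\Sigma KU_2$ is $-1$. The class $1$ survives, so $\epsilon_2=0$. Thus $d_2(x^2)$ maps to $x^4\neq0$, and the group in bidegree $(2,0)$ does not survive.
\end{proof}

\end{document}
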